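\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prb}[thm]{Problem}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\floatstyle{boxed}\newfloat{Algorithm}{ht}{alg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ten}{Ten}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
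\newcommand{\ip}[2]{\langle#1,#2\rangle}

\begin{document}
\title{A Brunn--Minkowski inequality for moment maps,\\ with efficient sampling and volume computation\\ for quantum marginals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tensor scaling finds a quantum state whose one-body marginals have approximately prescribed spectra. We solve the corresponding \emph{sampling} and \emph{counting} problems. Given linear constraints on the spectra that can be met with inverse polynomial slack, we sample in polynomial time a Haar-random state conditioned on the constraints. We also estimate their probability, which is often exponentially small, up to a factor $1\pm\eps$. At points of inverse polynomial depth in the moment polytope, we sample from the states with exactly the given spectra, up to a small Wasserstein error, and we approximate the joint eigenvalue density. This density is the Duistermaat--Heckman function that governs the growth of Kronecker coefficients.

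The sets we sample from are not convex. Our main structural result is that they nevertheless obey a sharp Brunn--Minkowski inequality, valid for every representation of a product of unitary groups. Vectors are added only in pairs for which the spectra of the moment map add too. The proof uses optimal transport, with the target rotated by $\sqrt{-1}$. It follows that the plain Metropolis walk mixes in polynomial time for every Lipschitz potential that is convex in the marginal spectra.
\end{abstract}

\tableofcontents

\section{Introduction and summary of results}

\subsection{Beyond membership in moment polytopes}

We start with four questions.
\begin{enumerate}
\item \textbf{Transportation:} What does a random nonnegative matrix with given row and column sums look like?
\item \textbf{Sums of Hermitian matrices:} If $A$ and $B$ are randomly rotated matrices with known eigenvalues, how likely are the eigenvalues of $A+B$ to fall into a given region?
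\item \textbf{Quantum information:} What does a random multipartite pure state look like, given the spectra of its one-body marginals? How rare are such states?
\item \textbf{Representation theory:} How large are the Kronecker coefficients in a given region of partitions?
\end{enumerate}
Each has an existence version, answered by a \emph{moment polytope}. B\"urgisser, Franks, Garg, Oliveira, Walter and Wigderson~\cite{BFGOWW} showed that scaling algorithms decide approximate membership in these polytopes in polynomial time. The questions above ask for more. They concern the set of \emph{all} solutions that lie over a point of the polytope.

In the first two questions there are coordinates in which the relevant measure is the volume of an explicit convex body, a transportation polytope or a hive polytope. Random walks in convex bodies then apply~\cite{DFK,LS}. No such coordinates are known for the last two questions. We show that they are not needed: the inequality that makes random walks mix already holds in the original space of tensors.

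\subsection{Our setting}

Let $V=\Ten(n_0;n_1,\dots,n_d)=\CC^{n_0}\otimes\dots\otimes\CC^{n_d}$, and let $N=\dim_\CC V$. For $v\in V$ and $1\le i\le d$, the \emph{marginal} $\mu^{(i)}(v)$ is the partial trace of $vv^\dagger$ over all factors but the $i$-th. We write
\[
s(v)=\bigl(\spec\mu^{(1)}(v),\dots,\spec\mu^{(d)}(v)\bigr)
\]
for the list of spectra, each in nonincreasing order. It is invariant under $K=U(n_1)\times\dots\times U(n_d)$. Each spectrum sums to $\norm v^2$, so $\norm v^2$ is a linear function of $s(v)$.

Let $\BB$ be the closed unit ball of $V$, and $\sigma$ the uniform (Haar) probability measure on the unit sphere. The \emph{moment polytope} $\Delta$ is the image of the unit sphere under $s$.

\begin{prb}[Sampling and counting with prescribed marginals]\label{prb:main}
Given a convex set $C$ of spectra, sample $v\sim\sigma$ conditioned on $s(v)\in C$, and estimate the probability $\sigma(s\in C)$.
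\end{prb}

Rejection sampling does not solve this problem. The spectra of a random state are sharply concentrated, and natural events have probability $e^{-\Omega(N)}$. Scaling a random tensor does not solve it either, because scaling distorts the measure.

More generally, let $V$ be any finite-dimensional unitary representation of $K$. A tuple $X$ of Hermitian matrices then acts on $V$ as a Hermitian operator. The \emph{moment map} is defined by $\sum_i\tr[\mu^{(i)}(v)X^{(i)}]=\ip v{Xv}$, and $s(v)$ is again its list of spectra. The following notion is central to the paper.

\begin{dfn}[Compatible vectors]
Two vectors $v,w\in V$ are \emph{compatible} if
\[
s(av+bw)=a^2s(v)+b^2s(w)\qquad\text{for all }a,b\in\RR.
\]
For $0<t<1$ we write $[v,w]_t=\sqrt{1-t}\,v+\sqrt t\,w$.
\end{dfn}

If $v$ and $w$ are compatible, then the spectra of $[v,w]_t$ move linearly in $t$. Compatibility is a closed condition, and it is preserved when $v$ and $w$ are multiplied by real scalars.

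\subsection{Prior work}

Convexity of $\Delta$ is due to Guillemin--Sternberg, Mumford and Kirwan~\cite{GS,NM,Kirwan}. The algorithms of~\cite{BFGOWW} were extended to general representations in~\cite{BFGOWW19}, and recently to convex optimization over moment polytopes~\cite{DSW}. All of these produce a single solution. Their running times are polynomial in the inverse of the accuracy in the spectra.

The law of $s(v)$ is a nonabelian Duistermaat--Heckman measure. Okounkov~\cite{Okounkov} and Graham~\cite{Graham} proved log-concavity theorems for such measures. These are statements about the image of $s$, and they give no way to evaluate the density or to move among the vectors with given spectra. Christandl, Doran, Kousidis and Walter~\cite{CDKW} gave an exact algorithm for the density, which is not polynomial-time when the dimensions grow. Collins and McSwiggen~\cite{CM} obtained integral formulas for related marginal problems. Exact computation of Kronecker coefficients is \#P-hard~\cite{BI}.

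Efficient algorithms are known in several cases that have an explicit polytope of coordinates. These include Littlewood--Richardson coefficients deep inside their cone~\cite{Narayanan}, closed random polygons~\cite{CS}, and Harish-Chandra--Itzykson--Zuber densities~\cite{LMV}. To our knowledge, no polynomial-time algorithm for Problem~\ref{prb:main} has been published, even for format $n\times n\times n$.

\subsection{Summary of results}

Our structural result holds for all representations. Below, $\vol$ and all integrals refer to Lebesgue measure on $V\cong\RR^{2N}$.

\begin{thm}[Brunn--Minkowski inequality for moment maps]\label{thm:bm}
Let $V$ be a unitary representation of complex dimension $N$ of a product $K$ of unitary groups.
\begin{enumerate}
\item Let $0<t<1$. Let $f,g\colon V\to[0,\infty)$ be $K$-invariant, upper semicontinuous and compactly supported. Let $h\ge0$ be a Borel function with $h([v,w]_t)\ge f(v)^{1-t}g(w)^t$ for all compatible $v,w$. Then
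\[
\int h\ \ge\ \Bigl(\int f\Bigr)^{1-t}\Bigl(\int g\Bigr)^t.
\]
\item Let $A,B\subseteq V$ be $K$-invariant compact sets of positive volume, and let $A\boxplus B$ be the set of sums $v+w$ over compatible $v\in A$, $w\in B$. Then
\[
\vol(A\boxplus B)^{1/N}\ \ge\ \vol(A)^{1/N}+\vol(B)^{1/N}.
\]
\end{enumerate}
\end{thm}

For tensors, equality holds in part~2 when $A$ and $B$ are balls centered at the origin. Applied to preimages under $s$, the theorem gives convexity of $\Delta$ and log-concavity of the eigenvalue distribution. What is new is that $A$ and $B$ may be \emph{arbitrary} invariant sets. This is what is needed to exclude bottlenecks for a random walk.

We state the algorithmic results for tensors; Section~\ref{sec:ext} treats other representations. A \emph{constraint system} $C$ is a finite list of rational inequalities $\ip{a_j}p\le b_j$ on the spectra $p$, normalized so that $\norm{a_j}_1\le1$ and $|b_j|\le1$. It has \emph{slack} $\delta\in(0,1]$ if some $p\in\Delta$ satisfies $\ip{a_j}p\le b_j-\delta$ for all $j$. For example, the box of radius $\delta$ around any point of $\Delta$ has slack $\delta$, also when the point is on the boundary. We write $|C|$ for the bit size of $C$.

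\begin{thm}[Sampling and counting]\label{thm:main}
There are randomized algorithms that take a tensor format, a number $\delta$, a constraint system $C$ with slack $\delta$, and $\eps\in(0,1)$, and do the following.
\begin{enumerate}
\item In time $\poly(N,|C|,1/\delta,\log(1/\eps))$, output a unit tensor whose law is within total variation distance $\eps$ of $\sigma$ conditioned on $s\in C$.
\item In time $\poly(N,|C|,1/\delta,1/\eps)$, output a number that is within a factor $1\pm\eps$ of $\sigma(s\in C)$ with probability at least $3/4$.
\end{enumerate}
\end{thm}

Part~1 is stated for exact real arithmetic. Section~\ref{sec:bits} gives the version for Turing machines.

We can also condition on exact spectra. As coordinates on spectra we use the $m=\sum_i(n_i-1)$ numbers that remain after dropping the last eigenvalue of each marginal. Let $Q(p,\eta)$ be the closed $\ell^\infty$-ball of radius $\eta$ around $p$ in these coordinates. We call $p$ \emph{$\delta$-deep} if $Q(p,\delta)\subseteq\Delta$. For format $n\times n\times n$, all but an $\eps$-fraction of $\Delta$ is $\eps/\poly(n)$-deep (Remark~\ref{rem:deep}).

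\begin{thm}[Exact spectra]\label{thm:fiber}
Let $p$ be a rational $\delta$-deep point of bit size $b$. The law of $s(v)$ under $\sigma$ has a density $\varphi$ that is continuous and positive at $p$. As $\eta\to0$, the measure $\sigma$ conditioned on $s\in Q(p,\eta)$ converges weakly to a measure $\sigma_p$ on $\{v:s(v)=p\}$. In randomized time $\poly(N,b,1/\delta,1/\eps)$ one can
\begin{enumerate}
\item output a tensor that can be coupled with a sample from $\sigma_p$ at expected distance at most $\eps$;
\item approximate $\varphi(p)$ within a factor $1\pm\eps$, with probability at least $3/4$.
\end{enumerate}
\end{thm}

Now take $d=3$ and $n_0=1$. For a triple $\lambda$ of partitions of $k$ with at most $n_1,n_2,n_3$ parts, let $g(\lambda)$ be the Kronecker coefficient and $V_\lambda$ the corresponding irreducible representation of $K$.

\begin{cor}[Sums of Kronecker coefficients]\label{cor:kron}
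Let $C$ have slack $\delta$. There is a threshold $k_0=\poly(N,1/\delta,1/\eps)$ such that, for every $k\ge k_0$, the sum $\sum_{\lambda/k\in C}g(\lambda)\dim V_\lambda$ can be approximated within a factor $1\pm\eps$ in randomized time $\poly(N,|C|,\log k,1/\delta,1/\eps)$.
\end{cor}

Our running times depend polynomially on $1/\delta$. In particular, we do not settle the question of~\cite{BFGOWW} whether tensor scaling can be done in time polynomial in the number of digits of accuracy. We extend that paper's solution of the quantum marginal problem from search to sampling and counting, at the same polynomial accuracy in the spectra.

\subsection{Simple example: the commutative case}

Let $K=U(1)^N$ act on $\CC^N$ by phases. Then $s(v)=(|v_1|^2,\dots,|v_N|^2)$, and $s$ pushes Lebesgue measure to a multiple of Lebesgue measure on $\RR_{\ge0}^N$. Two vectors are compatible exactly when $v_j$ and $w_j$ are at right angles in the complex plane for every $j$. So Theorem~\ref{thm:bm} is the classical Brunn--Minkowski inequality in $\RR^N_{\ge0}$.

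Consider the matrices $(v_{jk})$ for which $(|v_{jk}|^2)$ has prescribed row and column sums. This set is not convex. Still, after adjusting phases, any two of its points are joined inside the set by an arc $[v,w]_t$. For tensors we have no analogue of the coordinates $|v_j|^2$, but we will see that the arcs survive.

\subsection{Techniques and proof overview}

All our algorithms rest on the following elementary walk.

\begin{Algorithm}
\textbf{Input:} An $L$-Lipschitz function $W\colon\BB\to\RR$ with $L\ge1$, and $\eps\in(0,1)$.

\textbf{Output:} An approximate sample from the measure $\pi_W$ on $\BB$ with density proportional to $e^{-W}$.
\begin{enumerate}
\item Set $\tau=1/(8NL)$ and draw $v$ uniformly from $\BB$.
\item Repeat $T=\lceil c\,(NL)^4(L+\ln(1/\eps))\rceil$ times, where $c$ is an absolute constant:
\begin{itemize}
\item With probability $1/2$, do nothing.
\item Otherwise draw a standard Gaussian $z\in\RR^{2N}$ and set $y=v+\tau z$. If $y\in\BB$, replace $v$ by $y$ with probability $\min\{1,e^{W(v)-W(y)}\}$.
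\end{itemize}
\item Output $v$.
\end{enumerate}
\caption{The Metropolis walk of Theorem~\ref{thm:mix}}\label{alg:walk}
\end{Algorithm}

\begin{thm}[Rapid mixing]\label{thm:mix}
Suppose that $W(v)=U(s(v))$ for a convex function $U$, and that $W$ is $L$-Lipschitz on $\BB$. Then the output of Algorithm~\ref{alg:walk} is within total variation distance $\eps$ of $\pi_W$.
\end{thm}

The function $W$ itself is usually far from convex. The analysis has three steps.
\begin{enumerate}
\item{} [\textbf{Transport}]: The optimal transport map between two invariant densities is the gradient of an invariant convex function $\phi$. Invariance forces the cross terms between $v$ and $w=\mathrm i\nabla\phi(v)$ in the moment map to vanish, so the marginals of $[v,w]_t$ are linear in $t$. The factor $\mathrm i$ costs no volume, because multiplying a positive definite matrix by $\mathrm i$ gives a matrix with purely imaginary eigenvalues.
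\item{} [\textbf{Alignment}]: Adding matrices does not add their spectra. We attach to each marginal a chain of auxiliary matrices that records its eigenbasis. On the enlarged space, the spectra become linear functions of the moment map. Integrating out the chains produces the inverse of a Vandermonde determinant, which we can cancel because the Vandermonde determinant is log-concave.
\item{} [\textbf{Conductance}]: Moving an invariant set a short way toward all of $\BB$ increases its measure. This gives isoperimetry for invariant sets. The walk is equivariant and starts from an invariant distribution, so no other sets matter.
\end{enumerate}

\subsection{Additional discussion}

The first step adapts McCann's transport proof of the Pr\'ekopa--Leindler inequality~\cite{McCann,Villani}. Choosing a phase so that a cross term vanishes is an old device, familiar from the Toeplitz--Hausdorff theorem. Encoding flags by chains of matrices is standard in quiver theory~\cite{CBG}. The third step follows Lov\'asz and Simonovits~\cite{LS}. The exponent in Theorem~\ref{thm:bm} is that of the Szarek--Voiculescu inequality for restricted Minkowski sums~\cite{SV}. Their restriction retains most pairs of points, whereas ours typically retains a set of pairs of measure zero.

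The transport map and the chains appear only in the proofs. The algorithm computes nothing but eigenvalues of marginals, and its analysis uses no invariant theory.

\subsection{Conclusions and open problems}

Convexity of moment polytopes is accompanied by a volume inequality on the underlying representation, and this inequality makes sampling and counting tractable. Several questions remain.
\begin{itemize}
\item Can the dependence on $1/\delta$ be made polylogarithmic? This seems to require a walk whose steps adapt to the local geometry.
\item Does Theorem~\ref{thm:bm} have an analogue for invariant subvarieties, such as secant varieties? Our proof uses the linear structure of $V$.
\item What is the true mixing time? We have not tried to optimize it.
\end{itemize}

\subsection{Roadmap of the paper}

Section~\ref{sec:bm} proves Theorem~\ref{thm:bm}. Section~\ref{sec:analysis} proves Theorems~\ref{thm:mix} and~\ref{thm:main}. Section~\ref{sec:fiber} proves Theorem~\ref{thm:fiber} and Corollary~\ref{cor:kron}. Section~\ref{sec:ext} covers other groups and representations.

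\section{The Brunn--Minkowski inequality}\label{sec:bm}

Section~\ref{sec:transport} proves a version of the inequality in which the moment maps add as matrices. Section~\ref{sec:chains} introduces the chains, and Section~\ref{sec:bmproof} combines the two. Inner products are antilinear in the first argument.

\subsection{Transport with a quarter turn}\label{sec:transport}

In this subsection $K$ is any compact Lie group acting unitarily on $V$. Let $\mathfrak p$ be the space of Hermitian operators $X$ on $V$ such that $\mathrm iX$ is the action of an element of the Lie algebra. The moment map is $\mu(v)\colon X\mapsto\ip v{Xv}$. We call $v$ and $w$ \emph{$K$-orthogonal} if $\Re\ip v{Xw}=0$ for all $X\in\mathfrak p$. In that case
\begin{equation}\label{eq:add}
\mu(av+bw)=a^2\mu(v)+b^2\mu(w)\qquad(a,b\in\RR).
\end{equation}

We use two standard facts.
\begin{itemize}
\item \textbf{Brenier--McCann} (see \cite{McCann} and \cite[Theorems 2.12 and 4.8]{Villani}). Let $f,g$ be compactly supported probability densities on $\RR^n$. There is a convex Lipschitz function $\phi$ on $\RR^n$ whose gradient pushes $f$ to $g$. Any two convex functions with this property have the same gradient $f$-almost everywhere. At $f$-almost every $x$, the map $\nabla\phi$ is differentiable in the sense of Alexandrov, its derivative $S(x)$ is symmetric and positive semidefinite, and $f(x)=g(\nabla\phi(x))\det S(x)$.
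\item \textbf{Area formula} (see \cite[Section 5.5]{AGS}). If a Borel map $\Theta$ is injective and approximately differentiable on a Borel set $E\subseteq\RR^n$, then $\int h\ge\int_E h(\Theta(x))\,|\det D\Theta(x)|\,dx$ for every Borel function $h\ge0$.
\end{itemize}

\begin{prp}\label{prp:pl}
Let $f,g\ge0$ be bounded, compactly supported, $K$-invariant Borel functions on $V$. Let $h\ge0$ be a Borel function with $h([v,w]_t)\ge f(v)^{1-t}g(w)^t$ for all $K$-orthogonal $v,w$. Then $\int h\ge(\int f)^{1-t}(\int g)^t$.
\end{prp}

\begin{proof}
We may assume $\int f=\int g=1$. The density $\tilde g(y)=g(\mathrm iy)$ is also $K$-invariant. Let $\nabla\phi$ push $f$ to $\tilde g$, with $\phi$ convex and Lipschitz. For each $k\in K$, the function $\phi\circ k$ has the same properties, and hence the same gradient $f$-almost everywhere. By Fubini's theorem, so does the Haar average of these functions. We may therefore assume that $\phi$ is $K$-invariant.

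Let $E\subseteq\{f>0\}$ be a Borel set of full $f$-measure on which $\nabla\phi$ and $S$ exist and $f=\tilde g(\nabla\phi)\det S$. For $v\in E$, put
\[
w(v)=\mathrm i\nabla\phi(v),\qquad\Theta(v)=[v,w(v)]_t.
\]

\emph{The vectors $v$ and $w(v)$ are $K$-orthogonal.} Differentiating $\phi(e^{\mathrm i\theta X}v)=\phi(v)$ at $\theta=0$ gives $\Re\ip{\mathrm iXv}{\nabla\phi(v)}=0$. The left side equals $-\Re\ip v{Xw(v)}$.

\emph{The map $\Theta$ is injective.} Suppose that $\Theta(v)=\Theta(v')$, and write $y=\nabla\phi(v)$, $y'=\nabla\phi(v')$. Then $v-v'$ is a real multiple of $\mathrm i(y-y')$, so $\Re\ip{y-y'}{v-v'}=0$. This quantity is the sum of the two nonnegative numbers
\[
\phi(v')-\phi(v)-\Re\ip y{v'-v}\qquad\text{and}\qquad\phi(v)-\phi(v')-\Re\ip{y'}{v-v'}.
\]
The first must vanish, so $y$ is a subgradient of $\phi$ at $v'$. As $\phi$ is differentiable at $v'$, we get $y=y'$, and then $v=v'$.

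\emph{The Jacobian is at least $(\det S)^t$.} Let $J$ be the real $2N\times2N$ matrix of multiplication by $\mathrm i$. On $E$ the matrix $S$ is positive definite. Hence $JS$ is similar to the real skew-symmetric matrix $S^{1/2}JS^{1/2}$. Its eigenvalues are $\pm\mathrm i\lambda_1,\dots,\pm\mathrm i\lambda_N$ with $\lambda_j>0$ and $\prod_j\lambda_j^2=\det S$. By the AM--GM inequality,
\[
\det D\Theta=\det\bigl(\sqrt{1-t}\,I+\sqrt t\,JS\bigr)=\prod_{j=1}^N\bigl(1-t+t\lambda_j^2\bigr)\ge\prod_{j=1}^N\lambda_j^{2t}=(\det S)^t.
\]
The area formula now gives
\[
\int h\ge\int_Ef(v)^{1-t}\,\tilde g(\nabla\phi(v))^t\,(\det S(v))^t\,dv=\int_Ef=1.\qedhere
\]
\end{proof}

\subsection{Aligning the marginals}\label{sec:chains}

Now let $K=U(n_1)\times\dots\times U(n_d)$. To each factor $U(n)$, where $n=n_i$, we attach a \emph{chain} of matrices $A_j\in\CC^{(j+1)\times j}$ for $1\le j<n$. We also attach new groups $U(1),\dots,U(n-1)$. Together with $U(n)$, they act by $A_j\mapsto u_{j+1}A_ju_j^{-1}$.

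Let $\tilde V$ be the space of pairs $(v,A)$, where $A$ lists the chains of all $d$ factors, and let $\tilde K$ be the enlarged group. With the convention $A_0=0$, the components of the moment map of $\tilde K$ along the $i$-th chain are
\[
M_j=A_{j-1}A_{j-1}^\dagger-A_j^\dagger A_j\quad(1\le j<n),\qquad M_n=A_{n-1}A_{n-1}^\dagger+\mu^{(i)}(v).
\]
We write $Y^0$ for the traceless part of a matrix $Y$. We call $(v,A)$ \emph{$\eta$-balanced} if $\norm{M_j^0}_F\le\eta$ for all $j$ and all chains, and \emph{balanced} if this holds with $\eta=0$.

\begin{lem}\label{lem:chains}\hfill
\begin{enumerate}
\item Every $v\in V$ extends to a balanced pair $(v,A)$.
\item If $(v,A)$ and $(w,A')$ are balanced and $\tilde K$-orthogonal, then $v$ and $w$ are compatible.
\item The $1$-balanced pairs $(v,A)$ with $v$ in a bounded set form a bounded set.
\end{enumerate}
\end{lem}

\begin{proof}
We consider one chain at a time. The $j\times j$ matrix $B_j=A_{j-1}A_{j-1}^\dagger$ is positive semidefinite and singular. Every such matrix arises from some $A_{j-1}$.

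(1) For any Hermitian $j\times j$ matrix $Y$, we can choose $A_{j-1}$ with $B_j=\lambda_{\max}(Y)I-Y$. Do this first for $Y=\mu^{(i)}(v)$, then for $Y=-A_{n-1}^\dagger A_{n-1}$, and so on.

(2) Suppose that $M_j=m_jI$ for all $j$. For $j<n$ we have $A_j^\dagger A_j=B_j-m_jI$. Hence $m_j\le0$, and the spectrum of $B_{j+1}$ consists of $0$ and the eigenvalues of $B_j$ shifted by $-m_j$. By induction, the eigenvalues of $B_n$ in nondecreasing order are $0,\,-m_{n-1},\,-m_{n-1}-m_{n-2},\dots$. Since $\mu^{(i)}(v)=m_nI-B_n$, the $k$-th largest eigenvalue of $\mu^{(i)}(v)$ is $m_n+\dots+m_{n-k+1}$.

So on balanced pairs, $s(v)$ is a fixed linear function of the moment map of $\tilde K$. By~\eqref{eq:add}, every real combination $a(v,A)+b(w,A')$ is balanced, and its moment map is the combination with coefficients $a^2$ and $b^2$. The claim follows.

(3) The smallest eigenvalue of $B_j$ is zero, so $\norm{B_j}_{\mathrm{op}}$ is the difference between its extreme eigenvalues. This gives $\norm{B_n}_{\mathrm{op}}\le2+2\norm{\mu^{(i)}(v)}_{\mathrm{op}}$, and $\norm{B_j}_{\mathrm{op}}\le2+2\norm{B_{j+1}}_{\mathrm{op}}$ for $j<n$.
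\end{proof}

This already gives a short proof that moment polytopes of representations are convex.

\begin{cor}
For all $v,w\in V$ there is a $k\in K$ such that $v$ and $kw$ are compatible.
\end{cor}

\begin{proof}
Extend $v$ and $w$ to balanced pairs $\tilde v$ and $\tilde w$. Choose $\tilde k\in\tilde K$ to maximize $\Im\ip{\tilde v}{\tilde k\tilde w}$. Stationarity says that $\tilde v$ and $\tilde k\tilde w$ are $\tilde K$-orthogonal. Apply Lemma~\ref{lem:chains}(2).
\end{proof}

Next we compute the volume of the chains above a given $v$. For a Hermitian matrix $Y$ with eigenvalues $y_1\ge y_2\ge\cdots$, let $D(Y)=\prod_{a<b}(y_a-y_b)$. Put $D(v)=\prod_iD(\mu^{(i)}(v))$. Since $D(v)$ is a product of nonnegative linear functions of $s(v)$,
\begin{equation}\label{eq:vdm}
D([v,w]_t)\ge D(v)^{1-t}D(w)^t\qquad\text{for compatible }v,w.
\end{equation}

\begin{lem}\label{lem:volume}
There are numbers $c_\eta>0$, independent of $v$, such that
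\[
c_\eta\vol\{A:(v,A)\text{ is $\eta$-balanced}\}\ \longrightarrow\ 1/D(v)\qquad(\eta\to0),
\]
uniformly on compact subsets of $\{D>0\}$.
\end{lem}

\begin{proof}
The volume factors over the chains, so it suffices to treat one. Let $\omega_{j,\eta}$ be the volume of the $\eta$-ball in the space of traceless Hermitian $j\times j$ matrices. Define conjugation-invariant functions of a Hermitian matrix by $I_{1,\eta}=1$ and
\[
I_{j+1,\eta}(Y)=\frac1{\omega_{j+1,\eta}}\int_{\CC^{(j+1)\times j}}\one\bigl\{\norm{(Y+AA^\dagger)^0}_F\le\eta\bigr\}\,I_{j,\eta}(-A^\dagger A)\,dA.
\]
The volume for the $i$-th chain is $I_{n,\eta}(\mu^{(i)}(v))\prod_{j=2}^n\omega_{j,\eta}$. We show by induction that $I_{j,\eta}(Y)$ tends to a positive constant times $1/D(Y)$, locally uniformly on $\{D>0\}$. This is clear for $j=1$.

Let $x_1>\dots>x_j>0$ be the eigenvalues of $A^\dagger A$. Then $AA^\dagger$ has spectrum $(x,0)$, and $D(x,0)=D(x)\prod_ax_a$. We use two classical formulas~\cite{Forrester}, both up to constant factors. By the complex Wishart formula, $dA$ induces the measure $D(x)^2\prod_ax_a\,dx$. By the Weyl integration formula, Lebesgue measure on traceless Hermitian matrices induces the measure $D(x,0)^2\,dx$ on the spectra of the matrices $(AA^\dagger)^0$. So the pushforward of $dA$ under $A\mapsto(AA^\dagger)^0$, which is conjugation-invariant, has density proportional to $1/\prod_ax_a$.

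It follows that $I_{j+1,\eta}(Y)$ is a constant times the average of $I_{j,\eta}(-A^\dagger A)/\prod_ax_a$ as $(AA^\dagger)^0$ ranges over the $\eta$-ball around $-Y^0$. If $Y$ stays in a compact subset of $\{D>0\}$ and $\eta$ is small, then $x$ stays in a compact subset of $\{x_1>\dots>x_j>0\}$. By induction, the function being averaged converges uniformly to a constant times $1/D(x,0)$. At the center of the ball, $D(x,0)=D(Y)$. This completes the induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bm}}\label{sec:bmproof}

\begin{proof}[Proof of part~1]
We may assume that $h$ is integrable. It then has lower semicontinuous majorants with integrals arbitrarily close to $\int h$, so we may also assume that $h$ is lower semicontinuous. Choose $R>0$ such that $f$ and $g$ vanish outside $R\BB$. Fix $\kappa>0$.

\emph{Case 1: $D>0$ almost everywhere.} By monotone convergence, we may assume that for some $\theta>0$, all gaps between consecutive eigenvalues in $s(v)$ are at least $\theta$ on the supports of $f$ and $g$. Let $\Omega$ be the compact set of all $v\in2R\BB$ whose gaps are at least $\theta/2$. Let $\chi_\eta$ be the indicator function of the $\eta$-balanced pairs. On $\tilde V$, define
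\[
F_\eta=fD\,\chi_\eta,\qquad G_\eta=gD\,\chi_\eta,\qquad H_\eta=(hD+\kappa)\one_\Omega\,\chi_\eta.
\]
The functions $F_\eta$ and $G_\eta$ are $\tilde K$-invariant and bounded. They are compactly supported by Lemma~\ref{lem:chains}(3).

We claim that these functions satisfy the hypothesis of Proposition~\ref{prp:pl} for all small $\eta$. Otherwise there are $\eta_l\to0$ and $\tilde K$-orthogonal pairs $(v_l,A_l)$, $(w_l,A_l')$ that violate it. Both pairs must be $\eta_l$-balanced. By~\eqref{eq:add} and convexity of the norm, so is their interpolation. With $z_l=[v_l,w_l]_t$, the violation therefore reads
\begin{equation}\label{eq:violation}
(hD+\kappa)(z_l)\,\one_\Omega(z_l)<(fD)(v_l)^{1-t}(gD)(w_l)^t.
\end{equation}
By Lemma~\ref{lem:chains}(3), a subsequence converges to balanced, $\tilde K$-orthogonal pairs $(v,A)$, $(w,A')$. Then $v$ and $w$ are compatible. So $z=[v,w]_t$ has gaps at least $\theta$, and it lies in the interior of $\Omega$. By semicontinuity, \eqref{eq:violation} gives $(hD)(z)+\kappa\le(fD)(v)^{1-t}(gD)(w)^t$. This contradicts the assumption on $h$ together with~\eqref{eq:vdm}, and proves the claim.

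Now apply Proposition~\ref{prp:pl}, multiply by $c_\eta$, and let $\eta\to0$. By Lemma~\ref{lem:volume},
\[
\int_\Omega\Bigl(h+\frac\kappa D\Bigr)\ge\Bigl(\int f\Bigr)^{1-t}\Bigl(\int g\Bigr)^t.
\]
Letting $\kappa\to0$ finishes this case.

\emph{Case 2: general $V$.} Let $E=\bigoplus_i\CC^{n_i\times n_i}$. Let $K$ act on $E$ by left multiplication, and let an extra factor $U(1)$ act on $E$ by scalars. The moment map of $(v,u)\in V\oplus E$ has components $\mu^{(i)}(v)+u_iu_i^\dagger$ and $\norm u^2$. The discriminants of these matrices are nonzero polynomials, so Case~1 applies to $V\oplus E$.

Multiply each of $f$, $g$ and $(h+\kappa)\one_{2R\BB}$ by $\one\{\norm u\le\eta\}$. For compatible vectors, $\norm u^2$ interpolates linearly. Moreover, if compatible vectors $(v_l,u_l)$, $(w_l,u_l')$ converge to $(v,0)$, $(w,0)$, then $v$ and $w$ are compatible in $V$. The compactness argument of Case~1 therefore shows that the three new functions satisfy the hypothesis of the theorem for small $\eta$. The volume of the $\eta$-ball in $E$ cancels from the resulting inequality. Let $\kappa\to0$.
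\end{proof}

\begin{proof}[Proof of part~2]
The set $A\boxplus B$ is compact. Put $a=\vol(A)^{1/N}$, $b=\vol(B)^{1/N}$ and $t=b/(a+b)$. The sets $A/\sqrt{1-t}$ and $B/\sqrt t$ both have volume $(a+b)^N$. Apply part~1 to their indicator functions, with $h=\one_{A\boxplus B}$.
\end{proof}

From here until Section~\ref{sec:ext}, $V$ is a space of tensors. For compatible $v,w\in\BB$ we then have
\begin{equation}\label{eq:near}
\norm{[v,w]_t}^2=(1-t)\norm v^2+t\norm w^2,\qquad\norm{[v,w]_t-v}\le t+\sqrt t\le2\sqrt t.
\end{equation}

\begin{cor}[Spherical version]\label{cor:sphere}
Let $A$ and $B$ be invariant compact subsets of the unit sphere. Let $Z$ be the set of all $[v,w]_t$ over compatible $v\in A$, $w\in B$. Then $\sigma(Z)\ge\sigma(A)^{1-t}\sigma(B)^t$.
\end{cor}

\begin{proof}
Thicken $A$ and $B$ radially within the shell $1\le\norm v^2\le1+\eta$. Interpolations of compatible vectors from the thickened sets stay in the shell, and their directions are within $O(\eta)$ of the compact set $Z$. Apply Theorem~\ref{thm:bm}(1), divide by the volume of the shell, and let $\eta\to0$.
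\end{proof}

\section{Analysis of Algorithm~\ref{alg:walk}}\label{sec:analysis}

Let $W$ be as in Theorem~\ref{thm:mix}, and write $\pi=\pi_W$. Let $P_x$ be the distribution after one step of the walk from $x$. The walk is lazy, is reversible with respect to $\pi$, and commutes with $K$. We write $A^r$ for the closed $r$-neighborhood of a set $A$.

\subsection{Isoperimetry and overlap}

\begin{lem}[Isoperimetry]\label{lem:iso}
For every invariant compact $A\subseteq\BB$ and $0<r\le1$, we have $\pi(A^r)\ge\pi(A)^{1-r^2/4}$.
\end{lem}

\begin{proof}
Put $t=r^2/4$. For compatible $v\in A$ and $w\in\BB$, the point $[v,w]_t$ lies in $A^r\cap\BB$ by~\eqref{eq:near}. By convexity of $U$, we have $W([v,w]_t)\le(1-t)W(v)+tW(w)$. Apply Theorem~\ref{thm:bm}(1) to $f=e^{-W}\one_A$, $g=e^{-W}\one_\BB$ and $h=e^{-W}\one_{A^r\cap\BB}$.
\end{proof}

\begin{lem}[Overlap]\label{lem:overlap}
Let $r=\tau/15$. If $x,x'\in\BB$ and $\norm{x-x'}\le r$, then $P_x(\BB\setminus S)+P_{x'}(S)\ge1/120$ for every Borel set $S\subseteq\BB$.
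\end{lem}

\begin{proof}
Put $n=2N$, so that $\tau=1/(4nL)$. Choose orthonormal real coordinates with $x=\norm xe_1$, and write $z=(z_1,z_\perp)$. Let $G$ be the set of points $y=x+\tau z$ with $-2\le z_1\le-1$ and $\norm{z_\perp}^2\le2n$. By Markov's inequality, the Gaussian proposal from $x$ lies in $G$ with probability at least $0.135\cdot\frac12\ge\frac1{15}$.

Every $y\in G$ satisfies $\norm y^2\le(1-\tau)^2+2n\tau^2\le1$. It is also within distance $2\tau\sqrt n+r<(\ln2)/L$ of both $x$ and $x'$. So the proposal $y$ is accepted with probability at least $1/2$ from either point.

The two Gaussian proposal distributions have total variation distance at most $r/(2\tau)=1/30$. Hence the minimum of their densities has mass at least $1/30$ on $G$. Taking acceptance and laziness into account, $P_x$ and $P_{x'}$ dominate a common measure of mass $1/120$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mix}}

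Let $S\subseteq\BB$ be an invariant Borel set with $\pi(S)\le1/2$. By reversibility, the flow out of $S$ is
\[
F=\int_SP_x(\BB\setminus S)\,d\pi(x)=\int_{\BB\setminus S}P_x(S)\,d\pi(x).
\]
Define the invariant sets
\[
S_1=\{x\in S:P_x(\BB\setminus S)<\tfrac1{240}\},\qquad S_2=\{x\in\BB\setminus S:P_x(S)<\tfrac1{240}\},
\]
and let $S_3=\BB\setminus(S_1\cup S_2)$. Adding the two expressions for $F$ gives $F\ge\pi(S_3)/480$.

We claim that $\pi(S_3)\ge r^2\pi(S)/12$, where $r=\tau/15$. If $\pi(S_1)\le\pi(S)/2$, this is clear. Otherwise, let $A\subseteq S_1$ be invariant and compact. By Lemma~\ref{lem:overlap}, $A^r$ is disjoint from $S_2$. So Lemma~\ref{lem:iso} gives $\pi(S_1)+\pi(S_3)\ge\pi(A)^{1-r^2/4}$. The $K$-orbit of a compact subset of $S_1$ is again a compact subset of $S_1$, so $\pi(A)$ can be taken arbitrarily close to $\pi(S_1)$. Since $\pi(S)/2<\pi(S_1)\le1/2$, we obtain
\[
\pi(S_3)\ge\pi(S_1)\bigl(2^{r^2/4}-1\bigr)\ge\frac{\ln2}8\,r^2\pi(S)\ge\frac{r^2}{12}\,\pi(S).
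\]

The walk induces a lazy reversible chain on the orbit space $\BB/K$. We have shown that this chain has conductance $\Phi\ge r^2/5760=\Omega((NL)^{-2})$.

Suppose that a lazy reversible chain starts from a distribution with density at most $M$ with respect to the stationary one. Then after $T$ steps it is within total variation distance $\sqrt M(1-\Phi^2/2)^T$ of stationarity~\cite[Corollary 1.5]{LS}. Here we can take $M=e^{2L}$, so the bound is at most $\eps$ for a suitable constant $c$.

Finally, $\pi$ and the law of the output are both $K$-invariant. Their total variation distance therefore equals that of their images in $\BB/K$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}

We pass from hard constraints to a Lipschitz penalty. The next lemma shows that little mass lies just outside the constraints. Put $\gamma(\delta)=4N\delta^{-1}\ln(16/\delta)$.

\begin{lem}\label{lem:growth}
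Let $\psi$ be a convex function of $s(v)$ that is $4$-Lipschitz in $v\in\BB$. Suppose that $\psi(v_0)\le-\delta$ for some $v_0\in\BB$, where $0<\delta\le1$. Let $m(u)$ be the fraction of the volume of $\BB$ on which $\psi\le u$. Then
\[
m(0)\ge(\delta/16)^{2N}\qquad\text{and}\qquad m(u)\le e^{\gamma(\delta)u}\,m(0)\quad\text{for all }u>0.
\]
\end{lem}

\begin{proof}
The ball of radius $\delta/16$ around $(1-\delta/16)v_0$ lies in $\BB$, and $\psi\le-\delta/2$ on it. So $m(-\delta/2)\ge(\delta/16)^{2N}$, which gives the first bound.

For the second, put $t=2u/(2u+\delta)\le2u/\delta$. If $v,w\in\BB$ are compatible with $\psi(v)\le u$ and $\psi(w)\le-\delta/2$, then $\psi([v,w]_t)\le(1-t)u-t\delta/2=0$. By Theorem~\ref{thm:bm}(1),
\[
m(0)\ge m(u)^{1-t}\,m(-\delta/2)^t\ge m(u)\,(\delta/16)^{4Nu/\delta}.\qedhere
\]
\end{proof}

Given a constraint system $C$ with slack $\delta$, define
\[
\psi(v)=\max_j\bigl(\ip{a_j}{s(v)}-b_j\norm v^2\bigr),\qquad S_0=\{v\in\BB:\psi(v)\le0\}.
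\]
For $v,w\in\BB$ we have $\norm{vv^\dagger-ww^\dagger}_{\tr}\le2\norm{v-w}$. So each eigenvalue of each marginal is $2$-Lipschitz on $\BB$, and so is $\norm v^2$. Thus $\psi$ satisfies the hypotheses of Lemma~\ref{lem:growth}, and $|\psi|\le2$ on $\BB$.

The function $\psi$ is homogeneous. Hence $m(0)=\sigma(s\in C)$, and normalizing a uniform point of $S_0$ gives exactly the conditional distribution we want.

For $\beta\ge0$, let $\pi_\beta$ be the measure $\pi_W$ with $W=\beta\psi_+$, where $\psi_+=\max\{\psi,0\}$. Theorem~\ref{thm:mix} applies to it with $L=1+4\beta$. Let $Z(\beta)$ be the average of $e^{-\beta\psi_+}$ over $\BB$, and fix $\beta_*=\lceil2\gamma(\delta)\rceil$. By Lemma~\ref{lem:growth},
\[
Z(\beta_*)=\int_0^\infty\beta_*e^{-\beta_*u}\,m(u)\,du\le\frac{\beta_*}{\beta_*-\gamma(\delta)}\,m(0)\le2m(0).
\]
Therefore $\pi_{\beta_*}(S_0)\ge1/2$.

\emph{Sampling.} Conditioned on $S_0$, the measure $\pi_{\beta_*}$ is uniform. Run Algorithm~\ref{alg:walk} for $\pi_{\beta_*}$ with accuracy $\eps/20$ until its output lies in $S_0$, and normalize that output. Conditioning on $S_0$ multiplies the total variation error by at most $4$. After $O(\log(1/\eps))$ runs, the probability of not having succeeded is below $\eps/2$, and we stop.

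\emph{Counting.} Since $Z(0)=1$, we have
\[
\sigma(s\in C)=m(0)=\pi_{\beta_*}(S_0)\prod_{j=0}^{\beta_*-1}\frac{Z(j+1)}{Z(j)},\qquad\frac{Z(j+1)}{Z(j)}=\EE_{\pi_j}\bigl[e^{-\psi_+}\bigr].
\]
Each of the $\beta_*+1$ factors is the mean of a $[0,1]$-valued function, and each is at least $e^{-2}$. By Hoeffding's inequality, polynomially many runs of Algorithm~\ref{alg:walk} estimate every factor to relative error $\eps/(3\beta_*+3)$, with total failure probability at most $1/4$. The product of the estimates has relative error at most $\eps$.\qed

\subsection{Bit complexity}\label{sec:bits}

On a Turing machine, we compute all random variables, eigenvalues and acceptance probabilities to precision $\zeta$. We couple this computation with the ideal one. The current point of the walk is the starting point plus the accepted increments. So, as long as the two computations make the same decisions, their points differ by at most $\zeta'=\zeta\cdot\poly(N,1/\delta,\log(1/\eps))$.

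A decision can differ in only three situations.
\begin{itemize}
\item A proposal $y$ lies within $\zeta'$ of the unit sphere. The variable $\norm y^2/\tau^2$ is noncentral $\chi^2$ with at least two degrees of freedom, so its density is at most $1/2$. This event has probability $O(\zeta'/\tau^2)$.
\item The uniform variable used for acceptance lies within $O(L\zeta')$ of its threshold.
\item A point tested for membership in $S_0$ has $|\psi|\le u$, where $u=O(\zeta')$. Applying Lemma~\ref{lem:growth} to $\psi$ and to $\psi+u$ gives
\begin{equation}\label{eq:shell}
e^{-\gamma(\delta/2)u}\,m(0)\le m(-u)\le m(u)\le e^{\gamma(\delta)u}\,m(0)\qquad(0<u\le\delta/2).
\end{equation}
So this event has probability $O(\gamma(\delta/2)u)$ under $\pi_{\beta_*}$.
\end{itemize}
A uniform point of $S_0$ has norm below $\eps$ with probability at most $\eps^2$, so the final normalization is also stable. Hence $O(\log(N/(\delta\eps)))$ bits of precision suffice, after adjusting the accuracy of the walk. Part~2 of Theorem~\ref{thm:main} holds as stated. In part~1, the rational output is within distance $\eps$ of an exact sample with probability at least $1-\eps$.

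\section{Exact spectra and Kronecker coefficients}\label{sec:fiber}

\subsection{Proof of Theorem~\ref{thm:fiber}}

Apply Corollary~\ref{cor:sphere} to preimages of compact sets of spectra. It shows that the law of $s(v)$ is a log-concave measure. Its support is $\Delta$, which has nonempty interior in $\RR^m$ because $p$ is deep. By Borell's theorem~\cite{Borell}, the law has a log-concave density $\varphi$. Put $\Lambda=4N\ln(128/\delta)$.

\begin{lem}\label{lem:density}
We have $|\ln\varphi|\le\Lambda$ on $Q(p,\delta/2)$. On $Q(p,\delta/4)$, the function $\ln\varphi$ is $8\Lambda/\delta$-Lipschitz in the $\ell^\infty$-norm.
\end{lem}

\begin{proof}
Let $q\in Q(p,\delta/2)$ and $a=(\delta/128)^{2N}$. For $e\in\{\pm1\}^m$, the cube $Q(q+\delta e/4,\delta/8)$ lies in $\Delta$. It has volume at most $1$, and by Lemma~\ref{lem:growth} it has probability at least $a$. So it contains a point where $\varphi\ge a$. There is one such point in every open orthant around $q$. Hence $q$ lies in their convex hull, and $\varphi(q)\ge a$.

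Next, $\varphi\ge\sqrt{a\varphi(q)}$ on the cube $\frac12(q+Q(p,\delta/2))$, whose side length is $\delta/2$. Since $\int\varphi=1$ and $m\le N$, we get $\varphi(q)\le a^{-1}(2/\delta)^{2N}$. This proves the first claim. The second follows from the first by concavity of $\ln\varphi$.
\end{proof}

Let $0<\eps<1$, and set
\[
t=\min\{\eps^2/16,\ \eps/(32\Lambda)\},\qquad\eta_0=t\delta/8.
\]
By Lemma~\ref{lem:density}, the average of $\varphi$ over $Q(p,\eta)$ is within a factor $e^{\pm\Lambda t}$ of $\varphi(p)$ for every $\eta\le\eta_0$. The cube $Q(p,\eta_0)$ is a constraint system with slack $\eta_0$. So Theorem~\ref{thm:main}(2) approximates $\varphi(p)$, which proves part~2.

For part~1, let $E(q,\eta)$ be the set of unit tensors with $s\in Q(q,\eta)$. Let $\sigma^\eta$ be $\sigma$ conditioned on $E(p,\eta)$. We show that
\begin{equation}\label{eq:w1}
W_1(\sigma^\eta,\sigma^{\eta_0})\le\eps\qquad\text{whenever }\eta\le\eps\eta_0/(8m),
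\end{equation}
where $W_1$ is the Wasserstein distance on the unit sphere with the Euclidean metric of $V$.

Let $A\subseteq E(p,\eta)$ be invariant and compact, and let $q\in Q(p,\eta_0-\eta)$. Put $q'=p+(q-p)/t$, which lies in $Q(p,\delta/8)$, and let $B=E(q',\eta)$. By Lemma~\ref{lem:density},
\[
\sigma(B)\ge e^{-2\Lambda}\sigma(E(p,\eta))\ge e^{-2\Lambda}\sigma(A).
\]
Interpolations of compatible $v\in A$, $w\in B$ lie in $A^{2\sqrt t}\cap E(q,\eta)$. So Corollary~\ref{cor:sphere} gives
\[
\sigma\bigl(A^{2\sqrt t}\cap E(q,\eta)\bigr)\ge e^{-2\Lambda t}\sigma(A).
\]
Integrating over $q\in Q(p,\eta_0-\eta)$, we find
\[
(2\eta)^m\,\sigma\bigl(A^{2\sqrt t}\cap E(p,\eta_0)\bigr)\ge(2\eta_0-2\eta)^m\,e^{-2\Lambda t}\,\sigma(A).
\]
The averages of $\varphi$ over $Q(p,\eta)$ and $Q(p,\eta_0)$ differ by a factor of at most $e^{2\Lambda t}$. Therefore
\[
\sigma^{\eta_0}(A^{\eps/2})\ge(1-\eta/\eta_0)^m\,e^{-4\Lambda t}\,\sigma^\eta(A)\ge\sigma^\eta(A)-\eps/4.
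\]
By intersecting with $E(p,\eta)$, this extends to every invariant compact subset $A$ of the sphere.

Let $F$ be an invariant $1$-Lipschitz function on the sphere, shifted to take values in $[0,2]$. Apply the last inequality to the sets $\{F\ge u\}$ and integrate over $u\in[0,2]$. This gives $\EE_{\sigma^\eta}F\le\EE_{\sigma^{\eta_0}}F+\eps$. Both measures are invariant, so averaging over $K$ extends the inequality to all $1$-Lipschitz functions. Kantorovich duality now gives~\eqref{eq:w1}.

Since $\eps$ was arbitrary, \eqref{eq:w1} shows that $\sigma^\eta$ is Cauchy in $W_1$ as $\eta\to0$. Its limit $\sigma_p$ is supported on $\{s=p\}$ and satisfies $W_1(\sigma_p,\sigma^{\eta_0})\le\eps$. Theorem~\ref{thm:main}(1) samples approximately from $\sigma^{\eta_0}$ in polynomial time. Replacing $\eps$ by a constant fraction of itself completes the proof.\qed

\begin{rem}[Most points are deep]\label{rem:deep}
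Consider format $n\times n\times n$, and let $u_k$ be the uniform distribution on the first $k$ indices. Maximally entangled pairs show that $\Delta$ contains $(u_k,u_k,u_1)$ and its permutations for all $k\le n$. These $3n-2$ points span a full-dimensional simplex. Indeed, with $y^{(i)}_k=k(p^{(i)}_k-p^{(i)}_{k+1})$ and $p^{(i)}_{n+1}=0$, the barycentric coordinate of $(u_k,u_k,u_1)$ for $k\ge2$ is $(y^{(1)}_k+y^{(2)}_k-y^{(3)}_k)/2$. The coefficients are polynomially bounded, so $\Delta$ contains a cube of radius $1/\poly(n)$. Shrinking $\Delta$ by the factor $1-\eps/m$ toward the center of this cube retains a $(1-\eps)$-fraction of the volume. Every point of the shrunken polytope is $\eps/\poly(n)$-deep.
\end{rem}

\subsection{Proof of Corollary~\ref{cor:kron}}

The representation $V_\lambda$ occurs in $\Sym^k(V)$ with multiplicity $g(\lambda)$. For a unit tensor $v$, let $\Pr_v(\lambda)$ be the squared norm of the $\lambda$-isotypic component of $v^{\otimes k}$. The Haar average of $(vv^\dagger)^{\otimes k}$ is the maximally mixed state on $\Sym^k(V)$. Hence
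\[
\sum_{\lambda/k\in C}g(\lambda)\dim V_\lambda=\binom{N+k-1}{N-1}\,R_k,\qquad R_k:=\EE_{v\sim\sigma}\Pr\nolimits_v(\lambda/k\in C).
\]
The Keyl--Werner estimate~\cite{KW,ChM} bounds the probability of observing $\lambda^{(i)}$ by $(k+1)^{n_i(n_i-1)/2}e^{-kH}$. Here $H$ is the relative entropy of $\lambda^{(i)}/k$ with respect to $\spec\mu^{(i)}(v)$. By Pinsker's inequality and a union bound,
\[
\Pr\nolimits_v\bigl(\norm{\lambda/k-s(v)}_\infty>u\bigr)\le\xi:=3(k+1)^{N^2}e^{-ku^2/2}.
\]

Let $\psi$ and $m(\cdot)$ be as in Section~\ref{sec:analysis}. By homogeneity of $\psi$, we have $\sigma(\psi\le u)\le m(u)$ and $\sigma(\psi\le-u)\ge m(-u)$. Since $\norm{a_j}_1\le1$, it follows that
\[
m(-u)-\xi\le R_k\le m(u)+\xi.
\]
Take $u=\eps/(10\gamma(\delta/2))$. For all $k$ above a threshold $k_0=\poly(N,1/\delta,1/\eps)$, we have $\xi\le\frac\eps{10}(\delta/16)^{2N}\le\frac\eps{10}m(0)$. By~\eqref{eq:shell}, $R_k$ is then within a factor $1\pm\eps/4$ of $m(0)=\sigma(s\in C)$. Theorem~\ref{thm:main}(2) approximates this probability, and the binomial coefficient is computed exactly.\qed

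\section{Extensions}\label{sec:ext}

\subsection{Other representations}

Theorem~\ref{thm:bm} was proved for every representation of a product of unitary groups. Section~\ref{sec:analysis} used only three further properties of tensors: $\norm v^2$ is linear in $s(v)$, the map $s$ is Lipschitz on $\BB$, and $s$ can be computed efficiently. The first can be arranged by adding a factor $U(1)$ that acts by scalars.

So Theorems~\ref{thm:mix} and~\ref{thm:main} hold for every such representation with an efficiently computable moment map. In Theorem~\ref{thm:main}, the running time gains a polynomial dependence on the Lipschitz constant of $s$. This covers bosons and fermions, in time polynomial in the dimension of their state space. It also covers quiver representations, and finite frames with constraints on their norms and on the spectrum of their frame operator.

\subsection{Arbitrary compact groups}

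Proposition~\ref{prp:pl} holds for every compact Lie group $K$. Suppose that $K$ contains the scalars and that $W(v)=U(\mu(v))$, where $U$ is convex and $K$-invariant. Then the proof of Lemma~\ref{lem:iso} goes through with $K$-orthogonal pairs in place of compatible pairs, and so Theorem~\ref{thm:mix} holds for $W$.

For example, take $W=\beta\norm{\mu(v)}^2$ with $\beta\ge0$. This is the low-temperature Gibbs measure associated with Kirwan's norm-square function, which can have many nonminimal critical sets. On the unit ball, Algorithm~\ref{alg:walk} samples from it in a number of steps polynomial in $N$, $\beta$, the largest norm of a weight, and $\log(1/\eps)$.

\end{document}
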